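# Uniform boundedness of torsion and uniform open image for abelian varieties in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the uniform boundedness conjecture for torsion of abelian varieties in characteristic $p$, in every dimension and including the $p$-primary part. It holds over finitely generated fields with a bound depending on the degree, and over geometric function fields with a bound depending on the gonality. Under a mild condition on the monodromy, we also prove a uniform $\ell$-adic open image theorem for abelian schemes over bases of any dimension and points of any bounded degree.

## 1. Introduction

Throughout, $\kappa$ is an algebraically closed field of characteristic $p>0$, and $\ell\ne p$ is a prime. A *function field* is the function field of a curve over $\kappa$.

### Results

**Theorem A.** *Let $g,d\ge1$.*

1. *There is $N=N(p,g,d)$ such that $|A(L)_{\rm tors}|\le N$ for every function field $L$ of gonality at most $d$ and every $g$-dimensional abelian variety $A/L$ with zero $L/\kappa$-trace.*
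2. *Let $k$ be a finitely generated field of characteristic $p$. There is $N=N(k,g,d)$ such that $|A(k')_{\rm tors}|\le N$ for every extension $k'/k$ of degree at most $d$ and every $g$-dimensional abelian variety $A/k'$.*

For an abelian variety $A$ over a function field, let $\Pi_A\subset GL(T_\ell A)$ be the image of the absolute Galois group, and let $G_A$ be its Zariski closure. The Lie algebra $\mathfrak g_A$ of $\Pi_A$ is semisimple. Consider the following condition on a semisimple Lie algebra acting on $V_\ell A$:

> $(*)$ Every simple ideal acts nontrivially on the subspace killed by all the other simple ideals.

This holds if $\mathfrak g_A$ is simple, for example if $\mathfrak g_A=\mathfrak{sp}_{2g}$. It passes to products of abelian varieties. For $\kappa=\overline{\mathbb F}_p$, it can fail only if some geometrically simple factor of $A$ has infinite monodromy and potentially good reduction everywhere (Proposition 7.1).

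**Theorem B.** *There is $N=N(p,\ell,g,d)$ with the following property. Let $A$ be a $g$-dimensional abelian variety over a function field of gonality at most $d$, and assume that $\mathfrak g_A$ satisfies $(*)$. Then*
$$\Pi_A\supset G_A(\mathbb Q_\ell)\cap\bigl(1+\ell^N\operatorname{End}(T_\ell A)\bigr).$$

**Corollary C.** *Let $X$ be a normal variety of any dimension over a finitely generated field $k$ of characteristic $p$. Let $\Pi$ be the image of $\pi_1(X)$ on the $\ell$-adic Tate module of an abelian scheme over $X$. Assume that the derived algebra of $\operatorname{Lie}\Pi$ satisfies $(*)$. Then, for each $d$, the index $[\Pi:\Pi_x]$ is bounded as $x$ runs over the closed points of degree at most $d$ whose Galois image $\Pi_x$ is open in $\Pi$.*

In dimension at least two, the points where $\Pi_x$ is not open can be Zariski dense. The points $(a,a^{p^n})$ on the square of the Legendre family over $\mathbb F_p(t)$ are an example.

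The bounds $N$ are ineffective. I do not know whether $(*)$ can be removed from Theorem B. Theorem A does not use it.

### Previous work

For elliptic curves, uniform boundedness is due to Mazur and Merel [Me] over number fields. Over function fields of any characteristic, Poonen [Po] proved it in terms of the gonality.

Over function fields of characteristic zero, Bakker and Tsimerman [BT] treated real multiplication, and Looper and Yap [LY] proved the full analogue of Theorem A(1). Gao and Gu [GG] and Huang [Hu] gave explicit bounds.

In characteristic $p$, Gao and Gu treat $g=1$. Looper and Yap suggest that their method would apply given a conjectural Szpiro inequality of Hindry and Pacheco. Huang announces a characteristic $p$ variant of his argument, which concerns everywhere good reduction.

The earlier results in characteristic $p$ for arbitrary $g$ and arbitrary reduction concern one-parameter families. Cadoret and Tamagawa bounded the $\ell$-primary torsion in such a family [CT1]; see also [CT3]. They proved the uniform open image theorem over curves in characteristic zero [CT2]. Ambrosi [A] proved it for rational points of curves in characteristic $p$, for all geometrically Lie perfect local systems, and left points of bounded degree open. For congruences between two semistable elliptic curves, see Sajadi [Sa].

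### Method

The proofs play two estimates against each other.

* **Theorem 2.1** is a Szpiro inequality. After a $p$-power isogeny *that loses no rational point*, the height of an abelian variety is bounded linearly by its conductor and the genus of the base. Some isogeny is necessary, as $E\times E^{(p^n)}$ shows.
* **Theorem 3.1** concerns an arbitrary $\ell$-adic local system on an arbitrary variety. Along a generic sequence of curves whose monodromy groups degenerate, a certain conductor is negligible compared with the height.

The idea of deducing torsion bounds from a Szpiro inequality goes back to Frey and to Hindry and Silverman [HS], and it underlies [LY]. Section 2 builds on the use of Harder–Narasimhan filtrations and height one group schemes by Rössler [Rö] and Yuan [Yu]. Boundedness up to $p$-power isogeny over a fixed open curve was proved by Bakker, Shankar and Tsimerman [BST]. The observation that inertia elements have few fixed points on $\ell$-adic homogeneous spaces comes from [CT2] and is also used in [A]. Those papers feed it into the Riemann–Hurwitz formula. We feed it into a count of sections, which works in any dimension.

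### Conventions

We put $K=\kappa(t)$ and write $G_K$ for its absolute Galois group. We prove uniform bounds by considering sequences of counterexamples. Their constant fields can be embedded in a single $\kappa$, which changes neither the monodromy groups nor the vanishing of the trace.

**Heights.** Varieties over $\kappa$ are irreducible and embedded in projective space. For $L/K$ finite and $x\in X(L)$, put $h(x)=\deg x^*\mathcal O(1)/[L:K]$, where the degree is taken on the complete curve with function field $L$.

A morphism $\phi$ is locally given by forms with constant coefficients, so $h(\phi(x))\le c\,h(x)$. If $\phi$ is finite, integral equations for the coordinates also give $h(x)\le c\,h(\phi(x))$.

A sequence $x_n\in X(K)$ is *generic* if each proper closed subset of $X$ defined over $\kappa$ contains $x_n$ for only finitely many $n$.

**Conductors.** Let $M$ be an $\ell$-adic Galois representation of a function field, ramified at finitely many places. Put $f_v(M)=0$ if $M$ is unramified at $v$. Otherwise put $f_v(M)=1+b_v$, where $b_v\ge0$ is the largest $u$ such that the upper ramification group $I_v^u$ acts nontrivially. Put $f(M)=\sum_vf_v(M)$.

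If the action on $M'$ factors through the action on $M$, then $f(M')\le f(M)$. Since $\mathbb P^1$ is simply connected, a nontrivial representation of $G_K$ has $f\ge1$.

**Standard theorems.** We use the following.

* *Lang–Néron* [Co]. For an abelian variety over a finitely generated extension of $\kappa$, the rational points modulo the $\kappa$-points of the trace form a finitely generated group.
* *Semisimplicity* ([De, 3.4.13], [CT2, I, Theorem 5.8]). The $\ell$-adic monodromy group of an abelian scheme over a smooth $\kappa$-variety has semisimple Lie algebra.
* *Tate–Zarhin–Mori* [MB, XII]. Over a finitely generated field of characteristic $p$, the representation $V_\ell A$ is semisimple with commutant $\operatorname{End}(A)\otimes\mathbb Q_\ell$.
* A compact $\ell$-adic Lie group has open Frattini subgroup, and has finitely many open subgroups of each index.

## 2. A Szpiro inequality that keeps rational points

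Let $L/L_0$ be a finite Galois extension of function fields. Let $C$ be the smooth projective curve of $L$, of genus $g_C$. Let $A/L_0$ have dimension $g$, and assume that $A_L$ is semistable, with set of bad places $S\subset C$. Put $\delta=2g_C+|S|$, so that $\deg\Omega_C(S)=\delta-2$.

For $B$ isogenous to $A$ over $L$, let $\mathfrak t_B$ be the Lie algebra of its semiabelian model over $C$, and let $\omega_B=\mathfrak t_B^\vee$.

**Theorem 2.1.** *Put $\Lambda=\max(2p,g+1)$. There is an abelian variety $A'/L_0$, related to $A$ by an isogeny of $p$-power degree, such that the group $A(L_0)$ embeds in $A'(L_0)$ and*
$$\deg\omega_{A'}\le g\Lambda^g\delta .$$

We recall four facts.

**(a)** We have $\deg\omega_B\ge0$ [FC, V.2], $\deg\omega_{B^\vee}=\deg\omega_B$ [MB, IX.2.4], and $\omega_{B^{(p)}}=\mathrm{Fr}^*\omega_B$.

**(b)** The Kodaira–Spencer map is a map of bundles $\omega_B\to\mathfrak t_{B^\vee}\otimes\Omega_C(S)$ [FC, III.9]. It is functorial in $B$ and vanishes for Frobenius twists.

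**(c)** If $B$ is defined over $L_0$ and its Kodaira–Spencer map vanishes, then $B\cong B'^{(p)}$ for some $B'/L_0$.

Indeed, choose a polarization and a level structure over a finite Galois extension $L_1$. These deform uniquely, so the point of the fine moduli scheme has zero differential. It is therefore defined over $L_1^p$. Homomorphisms of abelian varieties are unaffected by purely inseparable field extensions. So the Galois descent datum descends too, and $B$ is defined over $L_0^p$.

**(d)** Subgroups of $B$ killed by Frobenius correspond to subbundles $\mathfrak a\subset\mathfrak t_B$ stable under the $p$-th power map $\mathrm{Fr}^*\mathfrak t_B\to\mathfrak t_B$. Such a subbundle defines a finite flat subgroup of the semiabelian model. Write $B/\mathfrak a$ for the quotient.

Frobenius factors as $B\to B/\mathfrak a\to B^{(p)}$, and the kernel of the second map has Lie algebra $\mathfrak t_B/\mathfrak a$. So the image of $\mathfrak t_{B/\mathfrak a}$ in $\mathrm{Fr}^*\mathfrak t_B$ is a subbundle of the same rank as $\mathfrak a$. It lies in $\mathrm{Fr}^*\mathfrak a$, because the Frobenius of $B/\mathfrak a$ has zero differential. Hence
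$$0\to\mathfrak t_B/\mathfrak a\to\mathfrak t_{B/\mathfrak a}\to\mathrm{Fr}^*\mathfrak a\to0,\qquad \deg\omega_{B/\mathfrak a}=\deg\omega_B-(p-1)\deg\mathfrak a.\tag{1}$$

The next lemma uses the Artin–Milne map, as in [Rö].

**Lemma 2.2.** *Let $\phi:B'\to B=B'/\mathfrak k$ be a quotient as in (d). If $\operatorname{Hom}(\mathrm{Fr}^*\mathfrak k^\vee,\Omega_C(S))=0$, then $\phi:B'(L)\to B(L)$ is bijective.*

*Proof.* The variety $B'^{(p)}$ has a canonical model over $L^p$. Pulling back the invariant forms of this model along $Q\in B'^{(p)}(L)$ gives a rational map of bundles $\partial Q:\mathrm{Fr}^*\omega_{B'}\dashrightarrow\Omega_C$. The construction is additive in $Q$ and functorial in $B'$. We have $\partial Q=0$ exactly when $Q$ is defined over $L^p$, that is, when $Q\in\mathrm{Fr}(B'(L))$.

At a good place the construction can be made integrally, so $\partial Q$ is regular. At $v\in S$, Raynaud's uniformization presents $B'$ as the quotient of a group $G$ by a constant lattice. Here $G$ is an extension of an abelian scheme over $\mathcal O_v$ by a split torus $T$. So $B'^{(p)}(L_v)$ is generated by the images of $G^{(p)}(\mathcal O_v)$ and $T^{(p)}(L_v)$. On the first group $\partial$ is regular, and on the second it is $d\log$. Thus $\partial Q$ is a map $\mathrm{Fr}^*\omega_{B'}\to\Omega_C(S)$.

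Let $\psi:B\to B'^{(p)}$ satisfy $\psi\phi=\mathrm{Fr}_{B'}$, so that $\phi^{(p)}\psi=\mathrm{Fr}_B$. Let $P\in B(L)$. By functoriality, $\partial(\psi P)$ kills the image of $\mathrm{Fr}^*\omega_B$. It therefore factors through $\mathrm{Fr}^*\mathfrak k^\vee$, and so it vanishes. Thus $\psi P=\psi\phi P'$ for some $P'\in B'(L)$. Since $\phi$ and $\psi$ are injective on points, the lemma follows. ∎

*Proof of Theorem 2.1.* Let $\mathcal I$ be the class of abelian varieties $B/L_0$ that are $p$-power isogenous to $A$ and such that $A(L_0)$ embeds in $B(L_0)$.

**Step 1.** *If $B\in\mathcal I$ and $\nu:=\mu_{\max}(\mathfrak t_{B^\vee})>\delta$, then some $B'\in\mathcal I$ has $\deg\omega_{B'}\le\deg\omega_B-(p-1)(\nu-g_C)$.*

By Riemann–Roch, $\mathfrak t_{B^\vee}$ has a line subbundle $\mathfrak m$ of degree at least $\nu-g_C>\nu/2$. For every such $\mathfrak m$ we have $p\deg\mathfrak m>\nu$, so the $p$-th power map vanishes on $\mathfrak m$. Thus $\mathfrak m$ defines a subgroup $\alpha_p\subset B_L^\vee$.

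The dual isogeny $B_{\mathfrak m}=(B^\vee/\mathfrak m)^\vee\to B_L$ also has kernel $\alpha_p$. By (a) and (1), the corresponding line subbundle $\mathfrak k\subset\mathfrak t_{B_{\mathfrak m}}$ has degree $-\deg\mathfrak m$. Since $p\deg\mathfrak m>\delta$, Lemma 2.2 shows that every point of $B(L)$ lifts to $B_{\mathfrak m}(L)$.

Let $\mathfrak a$ be the saturation of the sum of all these $\mathfrak m$. It is Galois stable and killed by the $p$-th power map. So $B'=(B^\vee/\mathfrak a)^\vee$ is defined over $L_0$. Choose $\mathfrak m_1,\dots,\mathfrak m_r$ whose direct sum is generically $\mathfrak a$. Then $\deg\mathfrak a\ge\sum\deg\mathfrak m_i\ge\nu-g_C$, and $B'_L$ is the fibre product of the $B_{\mathfrak m_i}$ over $B_L$.

Every point of $B(L_0)$ therefore lifts to $B'(L)$. The lift is unique, so it lies in $B'(L_0)$. Hence $B'\in\mathcal I$, and (a) and (1) give the inequality.

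**Step 2.** Choose $A'\in\mathcal I$ with $\deg\omega_{A'}$ minimal, and write $\omega=\omega_{A'}$. It suffices to show that $\mu_{\max}(\omega)\le\Lambda^g\delta$. Suppose not.

Let $\mu_1>\dots>\mu_s$ be the Harder–Narasimhan slopes of $\omega$, and put $\mu_{s+1}=-\infty$. Since $s\le g$, there is an index $j$ with
$$\mu_j>\Lambda m,\qquad m:=\max(\mu_{j+1},\delta).$$
Let $\omega^+\subset\omega$ be the step of the filtration with slopes at least $\mu_j$. Let $\mathfrak a=(\omega/\omega^+)^\vee\subset\mathfrak t_{A'}$.

All slopes of $\mathfrak a$ are at least $-m$. So $\mathfrak a$ becomes globally generated after twisting by a line bundle of degree $\lfloor m\rfloor+2g_C\le2m$. Hence $\mathrm{Fr}^*\mathfrak a$ is a quotient of a sum of line bundles of degree at least $-2pm>-\mu_j$. It has no nonzero map to $\mathfrak t_{A'}/\mathfrak a=(\omega^+)^\vee$. So $\mathfrak a$ is stable under the $p$-th power map.

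It is also Galois stable. Hence $B=A'/\mathfrak a$ lies in $\mathcal I$, and
$$\deg\omega_B=\deg\omega+(p-1)\deg(\omega/\omega^+)\le\deg\omega+(p-1)(g-1)m.$$
Step 1 and the minimality of $A'$ now give
$$\mu_{\max}(\mathfrak t_{B^\vee})\le\max\bigl(\delta,(g-1)m+g_C\bigr)\le gm .$$

By (b), the Kodaira–Spencer map of $B$ kills the image of $\omega_{A'^{(p)}}$. By (1), it factors through a map $\omega^+\to\mathfrak t_{B^\vee}\otimes\Omega_C(S)$. The slopes of the target are at most $(g+1)m<\mu_j$, so this map is zero.

By (c), $B=A''^{(p)}$ for some $A''/L_0$. The map $B\to A'^{(p)}$ is then the twist of an isogeny $\phi:A''\to A'$. The kernel of $\phi$ is killed by Frobenius, and its Lie algebra $\mathfrak k$ satisfies $\mathrm{Fr}^*\mathfrak k^\vee=\omega^+$. Since $\mu_j>\delta$, Lemma 2.2 applies, and $A''\in\mathcal I$. But
$$\deg\omega_{A''}=\tfrac1p\deg\omega^++\deg(\omega/\omega^+)<\deg\omega .$$
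This contradicts minimality. ∎

## 3. Curves with degenerating monodromy have little ramification

**Theorem 3.1.** *Let $X$ be a smooth $\kappa$-variety, and let $\Pi$ be the image of a continuous representation $\pi_1(X)\to GL_r(\mathbb Z_\ell)$. Let $H\subset\Pi$ be a closed subgroup, and let $\mathfrak n$ be the largest ideal of $\mathfrak g=\operatorname{Lie}\Pi$ contained in $\operatorname{Lie}H$.*

*Let $x_n\in X(K)$ be a generic sequence, inducing $\rho_n:G_K\to\Pi$ for some choice of paths. Assume that each open subgroup containing $H$ contains $\rho_n(G_K)$ for all large $n$.*

*Then $\rho_n(G_K)$ normalizes $\mathfrak n$ for large $n$. Let $M_n$ be the resulting representation of $G_K$ on $\mathfrak g/\mathfrak n$. For every $\varepsilon>0$ and all large $n$,*
$$f(M_n)\le\varepsilon\,h(x_n).$$

The idea is that, at its ramified places, the curve $x_n$ meets a very small part of a divisor in a high cover of $X$. A generic curve cannot do this often.

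*Proof.* We may assume $\dim X>0$, and we may shrink $X$ freely.

**Step 1: a good model.** The normalizer of $\mathfrak n$ is open and contains $H$. For large $n$, the point $x_n$ lifts to the corresponding cover. So we may assume that $\Pi$ normalizes $\mathfrak n$.

Let $X_1\to X$ be the Galois cover given by an open normal pro-$\ell$ subgroup of $\Pi$. De Jong's equivariant alteration theorem [dJ, Theorem 7.3] provides:

* a smooth projective variety $Z$ with a faithful action of a finite group $\Gamma$;
* a strict normal crossings divisor $D=\sum D_i$, with each $D_i$ smooth and $\Gamma$-stable, though possibly disconnected;
* a dominant equivariant morphism $Z\setminus D\to X_1$ such that $\kappa(Z)^\Gamma$ is finite and purely inseparable over $\kappa(X)$.

Replace $X$ by a small open subset of $Z/\Gamma$, over which $Z\to Z/\Gamma$ is étale and avoids $D$. The points $x_n$ lift to it over $K^{1/p^e}$ for a fixed $e$. This field is isomorphic to $K$, and has the same Galois group and ramification filtrations. Heights change by a bounded factor.

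Finally, replace $\Pi$ by the image of $\pi_1(X)$ in $\Pi\times\Gamma$, and replace $H$ by its preimage.

Now $\Pi=\operatorname{Gal}(\mathcal F/\kappa(X))$ for a field $\mathcal F\supset\kappa(Z)$, and $\Pi'=\ker(\Pi\to\Gamma)$ is pro-$\ell$. For $U\subset\Pi'$ open and normal in $\Pi$, let $Z_U$ be the normalization of $Z$ in $\mathcal F^U$. It is étale over $Z\setminus D$. Put $Z_\infty=\varprojlim Z_U$.

**Step 2: inertia elements move in families.** A *type* $\tau=(\sigma,\zeta,W)$ consists of:

* an element $\sigma\in\Gamma$;
* elements $\zeta_{i,k}\in\kappa^\times$, for all $i$ and all $k\ge0$, with $\zeta_{i,k+1}^\ell=\zeta_{i,k}$;
* a connected component $W$ of the scheme $Z^\sigma\cap\bigcap_{i\in J}D_i$, where $J$ is the set of $i$ for which some $\zeta_{i,k}\ne1$.

We require that $\sigma(t_i)/t_i$ take the value $\zeta_{i,0}$ at the points of $W$, where $t_i$ is a local equation of $D_i$. This value is the root of unity by which $\sigma$ acts on the fibre of $\mathcal O(-D_i)$. So it is constant on $W$, and it suffices to check the requirement at one point.

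Let $\xi\in Z_\infty(\kappa)$ lie over $z\in W(\kappa)$. Let $R$ be the henselization of $\mathcal O_{Z,z}$, and let $R_\infty$ be obtained by adjoining all $\ell$-power roots of the $t_i$. By Abhyankar's lemma, there is a $Z$-morphism $\operatorname{Spec}R_\infty\to Z_\infty$ sending the closed point to $\xi$. It is unique up to $\operatorname{Aut}(R_\infty/R)$.

There is a unique extension $\tilde\sigma$ of $\sigma$ to $R_\infty$ for which $\tilde\sigma(t_i^{1/\ell^k})/t_i^{1/\ell^k}$ has residue $\zeta_{i,k}$ for all $i,k$. It does not depend on the choice of the $t_i$ or their roots, and it commutes with $\operatorname{Aut}(R_\infty/R)$. Its restriction to $\mathcal F$ is therefore a well-defined element $\gamma_\tau(\xi)\in\Pi$. We have
$$\gamma_\tau(u\xi)=u\gamma_\tau(\xi)u^{-1}\qquad(u\in\Pi').$$
In particular, $\gamma_\tau\bmod U$ is a function on the closed points of the preimage $W_U\subset Z_U$ of $W$.

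*Claim: this function is locally constant.*

Choose $k$ such that $\ell^k$ kills $\Pi'/U$. Take a small $\sigma$-stable affine neighbourhood of $z$, and let $\mathcal S$ be the henselization of its ring along $W$. In $\mathcal S$, the unit $\sigma(t_i)/t_i$ has a unique $\ell^k$-th root equal to $\zeta_{i,k}$ on $W_{\rm red}$. These roots extend $\sigma$ to an automorphism $\tilde\sigma$ of the regular ring
$$\mathcal S'=\mathcal S[T_i]/(T_i^{\ell^k}-t_i).$$
It acts trivially on the reduced preimage $W'$ of $W$. Indeed, $T_i=0$ on $W'$ for $i\in J$, and $\zeta_{i,k}=1$ for $i\notin J$.

By Abhyankar's lemma, the normalized pullback $Y$ of $Z_U$ to $\mathcal S'$ is a finite étale $\Pi'/U$-torsor. For each $\gamma\in\Pi/U$ lifting $\sigma$, the pair $(\gamma,\tilde\sigma)$ gives an automorphism of the finite étale $W'$-scheme $Y|_{W'}$. Its fixed locus is open and closed. By the definition of $\gamma_\tau$, this is the locus where $\gamma_\tau\equiv\gamma$. Over the chosen neighbourhood, $Y|_{W'}\to W_U$ is finite and surjective. So the finitely many level sets of $\gamma_\tau\bmod U$ are closed, hence open. This proves the claim.

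Since $W$ is connected, $\Pi'$ permutes these level sets transitively.

**Step 3: few level sets have value in $HU$.** Call $\tau$ *essential* if some $\gamma=\gamma_\tau(\xi)$ acts nontrivially on $\mathfrak g/\mathfrak n$. In that case $W\ne Z$.

Let $\delta_U$ be the proportion of the level sets on which $\gamma_\tau$ lies in $HU/U$. It is the normalized Haar measure of $\{u\in\Pi':u\gamma u^{-1}\in HU\}$. As $U$ shrinks, it decreases to the measure of
$$\Sigma=\{u\in\Pi':u\gamma u^{-1}\in H\}.$$

We show that this measure is zero. The set $\Sigma$ is locally defined by analytic equations. If it had positive measure, it would have an interior point. Then $H$ would contain all $U_0$-conjugates of $\gamma_0$, for some conjugate $\gamma_0$ of $\gamma$ and some open subgroup $U_0$.

These conjugates generate a closed subgroup of $H$ normalized by $U_0$. Its Lie algebra is an ideal of $\mathfrak g$, and it contains $(1-\operatorname{Ad}\gamma_0)\mathfrak g$. So $\gamma_0$ acts trivially on $\mathfrak g/\mathfrak n$, a contradiction. Hence $\delta_U\to0$.

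**Step 4: an auxiliary divisor.** Let $\tau$ be essential. Let $\tilde Z$ be the blow-up of $Z$ along the scheme $W$, with exceptional Cartier divisor $F$. Fix a divisor $\Theta_\tau=\Theta$ on $\tilde Z$ such that $\Theta$ and $\Theta+F$ are very ample.

Let $\pi:\tilde Z_U\to\tilde Z$ be the normalization in $\mathcal F^U$; it maps to $Z_U$. Let $E_\tau=E$ be the part of $\pi^*F$ on which $\gamma_\tau$ lies in $HU/U$. By Step 2 it is open and closed in $\pi^*F$, so it is a Cartier divisor.

Fix an integer $m\ge1$. For $0\le j<am$, transitivity on the level sets gives
$$h^0(E,a\pi^*\Theta-jE)=\delta_U\,h^0\bigl(\pi^*F,\pi^*(a\Theta-jF)\bigr)\le\delta_U\,h^0\bigl(\pi^*F,a(1+m)\pi^*\Theta\bigr).$$
The inequality holds because $am\Theta+jF$ is globally generated. Put $s=\dim Z$. Summing over $j$ and using asymptotic Riemann–Roch, we get
$$h^0\bigl(\tilde Z_U,a(\pi^*\Theta-mE)\bigr)\ge\frac{a^s\deg\pi}{s!}\Bigl(\Theta^s-\delta_U\,sm(1+m)^{s-1}\,\Theta^{s-1}\!\cdot F\Bigr)-O(a^{s-1}).$$
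By Step 3, the bracket is positive for all sufficiently small $U$. A multiple of $\pi^*\Theta-mE$ is then effective. So every map from a smooth complete curve $C$ to $\tilde Z_U$, whose image is not contained in a certain proper closed subset, satisfies
$$\deg_CE_\tau\le\tfrac1m\deg_C\pi^*\Theta_\tau.\tag{2}$$

**Step 5: counting ramified places.** Let $y_n\in Z_\infty(K^{\rm sep})$ be the lift of $x_n$ that defines $\rho_n$. Let $w$ be a valuation of $K^{\rm sep}$ extending the normalized valuation at a place $v$ of $K$. Let $\xi\in Z_\infty(\kappa)$ and $z\in Z(\kappa)$ be the reductions of $y_n$ at $w$.

For a closed subscheme $W\subset Z$, let $w(W)$ be the least valuation at $y_n$ of a local equation of $W$ at $z$. It lies in $|\Gamma|^{-1}\mathbb Z_{\ge0}$. The numbers $a_i(v)=w(D_i)$ depend only on $v$, because the $D_i$ are $\Gamma$-stable. There is a constant $c$ with
$$\sum_v\sum_ia_i(v)\le c\,h(x_n).\tag{3}$$

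An element $\iota$ of the inertia group $I_w$ has a tame character $\theta_\iota:\mathbb Q/\mathbb Z\to\kappa^\times$, which sends $w(b)$ to the residue of $\iota(b)/b$. We attach to $\iota$ the following type $\tau$:

* $\sigma$ is the image of $\rho_n(\iota)$ in $\Gamma$;
* $\zeta_{i,k}=\theta_\iota(a_i(v)/\ell^k)$;
* $W$ is the component through $z$.

The point $y_n$ factors through a map $R_\infty\to K^{\rm sep}$, and this map intertwines $\tilde\sigma$ with $\iota$. Therefore
$$\rho_n(\iota)=\gamma_\tau(\xi).\tag{4}$$

Suppose that $M_n$ is ramified at $v$. We choose $\iota$ acting nontrivially on $M_n$, so that its type is essential, and such that
$$w(W)\ge f_v(M_n)/|\Gamma|.\tag{5}$$

*Wild case.* Choose $\iota\in I_w^{b_v}$ acting nontrivially. Then $\theta_\iota=1$, and $W$ is a component of $Z^\sigma$. Let $L$ be the field of definition of the image of $y_n$ in $Z$. It is Galois over $K$, of degree at most $|\Gamma|$.

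The upper ramification group of index $b_v$ is contained in the lower one of the same index. So $\iota(\varphi)-\varphi$ has order at least $1+b_v$ in $L$, for every $\varphi\in L$ integral at $w$. The ideal of $Z^\sigma$ is generated by the functions $\sigma(\varphi)-\varphi$. This gives (5).

*Tame case.* Fix once and for all a character $\theta:\mathbb Q/\mathbb Z\to\kappa^\times$ whose kernel is the $p$-primary part. Choose $\iota$ with $\theta_\iota=\theta$. It topologically generates tame inertia, so it acts nontrivially. Here (5) holds because $z\in W$ and $f_v=1$.

Now fix $\beta>0$, and discard the tame places with $\sum_ia_i(v)>\beta$. By (3), they contribute at most $c\,h(x_n)/\beta$ to $f(M_n)$. The types at the remaining places lie in a finite set $\mathcal T_\beta$ of essential types, independent of $n$.

Given $m$, choose $U$ so that (2) holds for all $\tau\in\mathcal T_\beta$. Let $C_n\to Z_U$ be the curve defined by $y_n$, and let $e_n$ be its degree over $\mathbb P^1$. For large $n$, it lifts to each $\tilde Z_U$ and satisfies (2), by genericity. Also $\rho_n(G_K)\subset HU$ for large $n$.

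By (4), each point of $C_n$ above a remaining ramified place then maps into some $E_\tau$, and (5) bounds its multiplicity there from below. Summing gives
$$f(M_n)\le\frac c\beta h(x_n)+|\Gamma|\sum_{\tau\in\mathcal T_\beta}\frac{\deg_{C_n}E_\tau}{e_n}\le\Bigl(\frac c\beta+\frac{c_\beta}m\Bigr)h(x_n).$$
The constant $c_\beta$ does not depend on $m$ or $U$, because $\deg_{C_n}(\pi^*\Theta_\tau)/e_n$ is a height on the fixed variety $\tilde Z$. Choosing first $\beta$ and then $m$ large proves the theorem. ∎

## 4. Three preparations

**Proposition 4.1.** *Let $A_n/K$ be abelian varieties of dimension $g$, with $f_n=f(V_\ell A_n)\ge1$. Let $P_n\in A_n(K)$ be torsion points. After passing to a subsequence, there are a smooth $\kappa$-variety $X$, an abelian scheme $\mathcal B/X$, a section $P$, and a generic sequence $x_n\in X(K)$ such that:*

* *$\mathcal B_{x_n}$ is isogenous to $A_n^8$;*
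* *$P(x_n)$ has the same order as $P_n$;*
* *$h(x_n)=O(f_n)$.*

*Proof.* The field $L_n=K(A_n[\ell^2])$ has bounded degree, and $A_n$ is semistable over it. By the conductor–discriminant formula, the discriminant of $L_n/K$ has degree at most $[L_n:K]f_n$. So $L_n$ has genus $O(f_n)$. By the Néron–Ogg–Shafarevich criterion, there are $O(f_n)$ bad places.

By Theorem 2.1, we may replace $(A_n,P_n)$ so that $\deg\omega_{A_n}=O(f_n)$ over $L_n$. This does not change $L_n$, $f_n$ or the order of $P_n$.

By Zarhin's trick, $B_n=(A_n\times A_n^\vee)^4$ has a principal polarization over $K$. View $P_n$ as a point of the first factor. Choose a symplectic level $\ell^2$ structure over $L_n$. We get a point $m_n$ of the fine moduli space $\mathcal M$, and a point $u_n$ above it in the universal abelian scheme $\mathcal U$.

The Hodge line bundle is ample on the minimal compactification of $\mathcal M$ [FC, V.2.5]. Hence $h(m_n)=O(\deg\omega_{B_n})=O(f_n)$.

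Tate's argument bounds $h(u_n)$. Cover $\mathcal M$ by finitely many affine opens over which $\mathcal U$ has a projective embedding with multiplication by $2$ given by quartic forms. Let $h'$ be the height of the fibre coordinates. The Nullstellensatz gives
$$h'(2Q)\ge4h'(Q)-c\,h(m_n)$$
on the fibre at $m_n$. Apply this to the multiple $Q$ of $P_n$ with largest $h'$. We get $3h'(P_n)\le c\,h(m_n)$, so $h(u_n)=O(f_n)$.

It remains to descend to $K$. We may assume that $\operatorname{Gal}(L_n/K)$ is a fixed subgroup $\Gamma\subset Sp_{16g}(\mathbb Z/\ell^2)$. It acts on $\mathcal U$ by changing the level structure. It acts freely on the open set $Y\subset\mathbb A^\Gamma$ of points with distinct coordinates.

By Riemann–Roch, choose $b_n\in L_n$ with a single pole, of order $O(f_n)$, at a point unramified over $K$. The conjugates of $b_n$ are distinct. The equivariant point $(u_n,(\sigma b_n)_\sigma)$ descends to a $K$-point $x_n$ of $(\mathcal U\times Y)/\Gamma$, of height $O(f_n)$. The universal abelian scheme and its tautological section descend to this free quotient, and their fibre at $x_n$ is $(B_n,P_n)$.

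Take a minimal closed subset containing $x_n$ for infinitely many $n$, and let $X$ be its smooth locus. ∎

**Lemma 4.2.** *Let $A$ be a simple abelian variety over a function field $L$. Let $M$ be a nonzero subrepresentation of a power of $V=V_\ell A$. Then $f_v(M)=f_v(V)$ for all $v$.*

*Proof.* Let $E$ be the centre of $\operatorname{End}(A)\otimes\mathbb Q$. Write $V=\bigoplus_{\lambda\mid\ell}V_\lambda$, over the places of $E$ above $\ell$.

Each $V_\lambda$ is isotypic under $G_L$. To see this, descend the curve, $A$ and its endomorphisms to a finitely generated constant field. The image of $G_L$ is normal in the arithmetic Galois image. After a finite extension of constants, the arithmetic group preserves each $G_L$-isotypic component. So does its commutant. By Tate–Zarhin–Mori, each such component is a sum of spaces $V_\lambda$.

It therefore suffices to show that if $I_v^u$ acts trivially on one $V_\lambda$, then it acts trivially on $V$.

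Let $I'\subset I_v$ be open. Then $V^{I'}$ is the rational Tate module of the special fibre of the Néron model over the corresponding local extension [ST]. The field $E$ acts up to isogeny on the toric and abelian parts of that fibre, with rational characteristic polynomials. So $V^{I'}$ is free over $E\otimes\mathbb Q_\ell$. Taking $I'=I_v$ settles the case $u=0$.

Let $u>0$, and choose an open normal subgroup $I'\subset I_v$ acting unipotently. The free modules $V^{I'I_v^u}\subset V^{I'}$ agree at $\lambda$, so they are equal. The group $I_v^u$ has finite image, so $V^{I_v^u}$ has a canonical complement, stable under $I_v$. This complement has no $I'$-invariants. By unipotence it is zero. ∎

The last lemma is Serre's Frattini argument.

**Lemma 4.3.** *Let $k$ be finitely generated of characteristic $p$, let $[k':k]\le d$, and let $A/k'$ be an abelian variety. There is an abelian variety $A_1$ of the same dimension, over an extension $k_1/\mathbb F_p(t)$ of degree bounded in terms of $k$ and $d$, such that $A(k')_{\rm tors}$ embeds in $A_1(k_1)$ and the two $\ell$-adic Galois images coincide.*

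*Proof.* If $k$ is finite, take $k_1=k'(t)$. Otherwise $k'$ is the function field of a normal variety $Y$, finite and flat of bounded degree over an open subset of an affine space over $\mathbb F_p(t)$.

After shrinking, $A$ extends to an abelian scheme over $Y$, and its finitely many rational torsion points extend to disjoint sections. Let $Y'\to Y$ be the cover given by the Frattini subgroup of the Galois image. Since $\mathbb F_p(t)$ is Hilbertian, the affine space has a rational point with exactly one point of $Y'$ above it. Specialize at the corresponding point of $Y$. ∎

## 5. Proof of Theorem A

**Part (1).** A function field of gonality at most $d$ is separable of degree at most $d$ over a copy of $K$. Weil restriction preserves rational points and the vanishing of the trace. So we may assume $L=K$.

For an abelian subvariety $B\subset A$, we have $|A(K)_{\rm tors}|\le|B(K)_{\rm tors}|\cdot|(A/B)(K)_{\rm tors}|$. So it suffices to treat simple $A$.

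Suppose the theorem fails. Then there are simple abelian varieties $A_n/K$, of fixed dimension and zero trace, with points $P_n\in A_n(K)$ of prime power orders tending to infinity. After passing to a subsequence, we can choose $\ell\neq p$ prime to all these orders. By Lang–Néron, $V_\ell A_n$ is nontrivial, so $f_n=f(V_\ell A_n)\ge1$. Let $X,\mathcal B,P,x_n$ be as in Proposition 4.1.

Let $T$ be the Tate module of $\mathcal B$ at a base point, and put $V=T\otimes\mathbb Q_\ell$. The compatible systems of $\ell$-power division points of $P$ form a $T$-torsor $\mathbb T$. The group $\pi_1(X)$ acts on $\mathbb T$ by affine transformations. Let $\Pi$ be its image, let $\mathfrak g=\operatorname{Lie}\Pi$, and let $\mathfrak u=\mathfrak g\cap V$ be the ideal of translations.

*We claim that $\mathfrak u\ne0$.* Otherwise $\mathfrak g$ is isomorphic to the monodromy algebra of $V$. It is then semisimple, so it fixes a point of the affine space over $\mathbb Q_\ell$ spanned by $\mathbb T$. Hence, on some finite étale cover $X_1\to X$, a nonzero multiple of $P$ is divisible by every power of $\ell$.

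By Lang–Néron, a further nonzero multiple comes from the trace, and so lies in a divisible subgroup of $\mathcal B(X_1)$. Taking the norm, some nonzero multiple $eP$ lies in a divisible subgroup of $\mathcal B(X)$. But $\mathcal B_{x_n}(K)$ is finitely generated, since $\mathcal B_{x_n}$ has zero trace. So $eP(x_n)=0$ for all $n$. This contradicts the growth of the orders, and proves the claim.

The order of $P(x_n)$ is prime to $\ell$. So $P(x_n)$ has a compatible system of $K$-rational division points, and $\rho_n(G_K)$ fixes a point $q_n\in\mathbb T$. Pass to a subsequence with $q_n\to q$, and let $H$ be the stabilizer of $q$ in $\Pi$. By compactness, each open subgroup containing $H$ contains $\rho_n(G_K)$ for large $n$. So Theorem 3.1 applies.

Nonzero translations fix no point, so $\mathfrak u\cap\operatorname{Lie}H=0$. Thus $\mathfrak u$ embeds in $M_n=\mathfrak g/\mathfrak n$. It is also a nonzero subrepresentation of $V\cong(V_\ell A_n)^8$. Lemma 4.2 and Theorem 3.1 give, for every $\varepsilon>0$ and large $n$,
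$$f_n=f(\mathfrak u)\le f(M_n)\le\varepsilon\,h(x_n).$$
This contradicts $h(x_n)=O(f_n)$ and $f_n\ge1$. ∎

**Part (2).** By Lemma 4.3, we may assume that the ground field has bounded degree over $\mathbb F_p(t)$. Replacing $t$ by a $p$-power root makes this extension separable. As above, we reduce to a simple abelian variety $A$ over $\mathbb F_p(t)$.

Let $A_0/\mathbb F_p$ be its trace. The trace commutes with extension of constants [Co]. So if $A_0=0$, part (1) applies.

Otherwise the trace map is an isogeny onto $A$. Every geometric torsion point of $A$ then comes from $A_0(\overline{\mathbb F}_p)$. It is therefore killed by $\chi(\mathrm{Frob})$, where $\chi$ is the characteristic polynomial of Frobenius on $A_0$. So the rational torsion is killed by $\chi(1)=|A_0(\mathbb F_p)|\le(1+\sqrt p)^{2\dim A}$. ∎

## 6. Proofs of Theorem B and Corollary C

The conductor of $A$ may be much larger than that of $\mathfrak g_A$, as happens for quadratic twists. The ideals of $\mathfrak g_A$ may also have conductors of very different sizes. The next lemma lets us treat each ideal at its own scale. It is the only place where $(*)$ is used.

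**Lemma 6.1.** *Let $A/K$ be such that $\mathfrak g_A$ satisfies $(*)$. Let $\mathfrak s$ be a minimal nonzero $G_K$-stable ideal of $\mathfrak g_A$. There is an abelian variety $B/K$, of dimension bounded in terms of $\ell$ and $\dim A$, such that:*

* *$B$ is geometrically isogenous to a factor of a power of $A$;*
* *$\mathfrak s$ acts faithfully on $V_\ell B$;*
* *$f(V_\ell B)\le f(\mathfrak s)$.*

*Proof.* Let $V_1\subset V_\ell A$ be the subspace killed by the ideal complementary to $\mathfrak s$. By $(*)$, the image $Q$ of $G_K$ in $GL(V_1)$ has Lie algebra $\mathfrak s$. So $\Delta=\ker(Q\to\operatorname{Aut}\mathfrak s)$ is finite.

Let $Q'\subset Q$ be the subgroup acting trivially modulo $\ell^2$ on a stable lattice, and let $L/K$ be the corresponding extension. The group $Q'$ is normal, torsion free and of bounded index. So $Q'\Delta=Q'\times\Delta$.

The representation $\operatorname{Ind}_{Q'}^QV_1$ embeds in $V_\ell(\operatorname{Res}_{L/K}A_L)$. Its subspace of $\Delta$-invariants is $\operatorname{Ind}_{Q'\times\Delta}^Q(V_1\boxtimes1)$. Choose an irreducible summand $M$ of this subspace on which $\mathfrak s$ acts nontrivially. By minimality, $\mathfrak s$ acts faithfully on $M$.

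Let $B$ be a simple factor of $\operatorname{Res}_{L/K}A_L$ whose rational Tate module contains $M$. The action on $M$ factors through $Q/\Delta$. So Lemma 4.2 gives $f(V_\ell B)=f(M)\le f(\mathfrak s)$. ∎

**Proposition 6.2.** *Let $A_n/K$ be abelian varieties of bounded dimension whose Lie algebras satisfy $(*)$. After passing to a subsequence, there is a compact $\ell$-adic Lie group $\Pi_0$ isomorphic to an open subgroup of every $\Pi_{A_n}$.*

*Proof.* Write $\mathfrak g_{A_n}=\mathfrak s_{1,n}\oplus\dots\oplus\mathfrak s_{r,n}$ as a sum of minimal $G_K$-stable ideals. We may assume that $r$ is constant and positive. Put $f_{i,n}=f(\mathfrak s_{i,n})$, and number the ideals so that
$$1\le f_{1,n}\le\dots\le f_{r,n}.$$

For each $i$, apply Lemma 6.1 and then Proposition 4.1 with zero torsion points. We get an abelian scheme $\mathcal B_i$, and points $x_{i,n}$ of its base with height $O(f_{i,n})$.

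After passing to a subsequence, $(x_{1,n},\dots,x_{i,n})$ is generic in a smooth variety $X_i$, and the projections $X_r\to\dots\to X_1$ are dominant. By our numbering, this point of $X_i$ has height $O(f_{i,n})$.

Let $\mathfrak G_i$ be the monodromy algebra of $\mathcal B_1\times\dots\times\mathcal B_i$ over $X_i$. It is semisimple and is a quotient of $\mathfrak G_{i+1}$. We may therefore regard $\mathfrak G_1\subset\dots\subset\mathfrak G_r$ as ideals of $\mathfrak G_r$, with the quotient maps given by projection.

Let $\Pi_n$ be the image of $G_K$ in the monodromy group over $X_r$. By Lemma 6.1, its Lie algebra is identified with $\mathfrak g_{A_n}$. After a diagonal argument, there is a closed subgroup $H$ such that $\Pi_nU=HU$ for each open normal subgroup $U$ and all large $n$. Let $\mathfrak n_i$ be the largest ideal of $\mathfrak G_i$ contained in the projection of $\operatorname{Lie}H$.

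Theorem 3.1, applied on $X_i$, gives $f(\mathfrak G_i/\mathfrak n_i)=o(f_{i,n})$ along our sequence. So, for large $n$, the equivariant homomorphism $\mathfrak s_{i,n}\to\mathfrak G_i/\mathfrak n_i$ is not injective. By minimality it is zero. Since $\mathfrak s_{i,n}$ injects into $\mathfrak G_i$, it injects into $\mathfrak n_i$.

Put $\mathfrak n=\sum\mathfrak n_i$. The projection $\operatorname{Lie}\Pi_n\to\mathfrak n$ is injective on each simple ideal, so it is injective.

On the other hand, $\operatorname{Lie}H\to\mathfrak n$ is surjective. Indeed, the projection of $\operatorname{Lie}H$ to $\mathfrak n_1+\dots+\mathfrak n_i\subset\mathfrak G_i$ contains $\mathfrak n_i$. By induction it surjects onto $\mathfrak n_1+\dots+\mathfrak n_{i-1}$, so it is the whole sum.

Hence the image $\bar H$ of $H$ in $\operatorname{Aut}\mathfrak n$ is open. For large $n$, the image of $\Pi_n$ lies in $\bar H$ and surjects onto its Frattini quotient. So $\Pi_n\to\bar H$ is surjective, with finite kernel.

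Consider the image of $G_K$ on the Tate module of $A_n\times\prod_i\mathcal B_{i,x_{i,n}}$. It surjects with finite kernel onto both $\Pi_{A_n}$ and $\bar H$. Its level $\ell^2$ subgroup is torsion free and has bounded index. This subgroup therefore embeds as an open subgroup of $\Pi_{A_n}$, and as an open subgroup of bounded index in $\bar H$. The group $\bar H$ has only finitely many such subgroups. ∎

**Lemma 6.3.** *Let $\Pi_0$ be a compact $\ell$-adic Lie group with semisimple Lie algebra $\mathfrak g_0$, and let $r\ge1$. There is $N$ such that the image of every continuous homomorphism $\phi:\Pi_0\to GL_r(\mathbb Z_\ell)$ contains all elements of $1+\ell^NM_r(\mathbb Z_\ell)$ lying in its Zariski closure.*

*Proof.* Choose a lattice $\mathfrak l\subset\mathfrak g_0$ so small that $\exp\mathfrak l$ lies in every open subgroup of index at most $|GL_r(\mathbb Z/\ell^2)|$. Then $d\phi(\mathfrak l)\subset\ell^2M_r(\mathbb Z_\ell)$, and $\exp d\phi(\mathfrak l)\subset\phi(\Pi_0)$.

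The algebra $\mathfrak g=d\phi(\mathfrak g_0)$ is semisimple, so it is the Lie algebra of the Zariski closure. Its Killing form is integral on the Lie lattice $\mathfrak l'=\mathfrak g\cap M_r(\mathbb Z_\ell)$. Hence $\mathfrak l'$ lies in the dual lattice of $d\phi(\mathfrak l)$.

Since $\mathfrak g_0$ has finitely many quotients, there is $N\ge2$, independent of $\phi$, with $\ell^N\mathfrak l'\subset d\phi(\mathfrak l)$. An element as in the statement has its logarithm in $\ell^N\mathfrak l'$, so it lies in $\phi(\Pi_0)$. ∎

*Proof of Theorem B.* Suppose that $A_n$ violates the conclusion with $N=n$. Let $R_n$ be its Weil restriction to $K$ along a separable extension of degree at most $d$. Geometrically, $R_n$ is a product of conjugates of $A_n$, so it satisfies $(*)$. An open subgroup of index at most $d!$ in $\Pi_{R_n}$ maps onto an open subgroup of $\Pi_{A_n}$.

Apply Proposition 6.2 to the $R_n$, and shrink $\Pi_0$. We obtain one group $\Pi_0$ that maps onto an open subgroup of $\Pi_{A_n}$ for infinitely many $n$.

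The Zariski closure of this open subgroup contains the identity component $G_{A_n}^\circ$. Every element of $G_{A_n}(\mathbb Q_\ell)$ congruent to $1$ modulo $\ell^2$ lies in $G_{A_n}^\circ$, since its eigenvalues generate a torsion-free group. Lemma 6.3 now gives a contradiction. ∎

*Proof of Corollary C.* Let $\Pi^{\rm geo}$ be the image of the kernel of $\pi_1(X)\to G_{\mathbb F_p}$. Spreading out over $\mathbb F_p$ shows that its Lie algebra is semisimple. The quotient $\Pi/\Pi^{\rm geo}$ is abelian. So $\operatorname{Lie}\Pi^{\rm geo}$ is the derived algebra $\mathfrak g'$ of $\operatorname{Lie}\Pi$.

Let $x$ have degree at most $d$, with $\Pi_x$ open. By Lemma 4.3, $\Pi_x$ is the Galois image of an abelian variety over an extension of $\mathbb F_p(t)$ of bounded degree. By the same reasoning as above, its geometric monodromy algebra is $\mathfrak g'$. Theorem B then shows that $\Pi_x$ contains an open subgroup of $\Pi^{\rm geo}$ independent of $x$. Finally, the image of $\Pi_x$ in $\Pi/\Pi^{\rm geo}$ has index at most $d$. ∎

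## 7. Bad reduction implies $(*)$

**Proposition 7.1.** *Let $\kappa=\overline{\mathbb F}_p$. Let $A$ be a geometrically simple abelian variety over a function field. If $A$ does not have potentially good reduction at some place $v$, then $\mathfrak g_A$ satisfies $(*)$.*

*Proof.* After a finite extension, $A$ comes from an abelian scheme over an affine curve $U/\mathbb F_q$, is semistable at $v$, and has connected arithmetic monodromy group. Let $M$ be an irreducible constituent of $V_\ell A\otimes\overline{\mathbb Q}_\ell$ under this group. It suffices to show that only one simple ideal of $\mathfrak g_A\otimes\overline{\mathbb Q}_\ell$ acts nontrivially on $M$.

Suppose instead that $M=M_1\otimes M_2$, where $M_1$ and $M_2$ are nontrivial representations of complementary ideals. Let $\mathsf N\in\mathfrak g_A$ be the logarithm of the monodromy at $v$. It satisfies $\mathsf N^2=0$.

The largest subrepresentation killed by $\mathsf N$ is defined over $\mathbb Q_\ell$, so it is zero by Lemma 4.2. Thus $\mathsf N\ne0$ on $M$. Since $\mathsf N^2=0$, it acts on only one tensor factor, say $M_1$.

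The spaces $\mathcal E_i=\operatorname{End}(M_i)$ are lisse sheaves on $U$, pure of weight $0$. Their Frobenius eigenvalues are ratios of Frobenius eigenvalues of $A$.

The monodromy algebra of $\mathcal E_2$ is nonzero and semisimple. By Chebotarev's theorem, some Frobenius eigenvalue of $\mathcal E_2$ is not a root of unity. By Kronecker's theorem, it is a nonunit at some place of $\overline{\mathbb Q}$, necessarily above $p$. Use this place to define slopes, and let $r_i(s)$ be the largest slope of $\mathcal E_i$ at a closed point $s$.

The slopes of $A$ lie in $[0,1]$, so $r_1(s)+r_2(s)\le1$. The slopes of each $\mathcal E_i$ are symmetric about $0$, so $r_2(s_0)=\eta>0$ for some $s_0$.

By Drinfeld and Kedlaya [DK, Theorem 1.3.3], the largest slope of a lisse sheaf with algebraic Frobenius eigenvalues on a curve takes its maximum value at all but finitely many points. After shrinking $U$, we therefore have $r_2\ge\eta$ everywhere. All slopes of $\mathcal E_1$ then lie in $[-1+\eta,1-\eta]$. Consequently, the Euler product $L(U,\mathcal E_1,T)$ converges $p$-adically and is nonzero when $T$ has the same valuation as $q$.

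On the other hand, $\mathsf N\in\mathcal E_1^{I_v}$ is an eigenvector of geometric Frobenius at $v$, with eigenvalue $q^{-\deg v}$. The kernel of the boundary map from the inertia invariants to $H^1_c(U_\kappa,\mathcal E_1)$ comes from $H^0(U_\kappa,\mathcal E_1)$, which has weight $0$. So $H^1_c$ has an eigenvalue $\alpha$ equal to $q^{-1}$ times a root of unity.

We have $H^0_c=0$, and $H^2_c$ has weight $2$. By the trace formula, $T=\alpha^{-1}$ is a zero of $L(U,\mathcal E_1,T)$. This is a contradiction. ∎
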